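\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\sfS}{\mathsf{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\underline}
\newcommand{\Cov}{\operatorname{Cov}}

\title[A rigid interface in two dimensions]{A Rigid Interface in Two Dimensions: Failure of the Aizenman--Higuchi Theorem for General Finite-Range Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Aizenman--Higuchi theorem states that the 2d Ising model has no Gibbs states other than the mixtures of its two pure phases. The usual explanation, that one-dimensional interfaces always fluctuate, suggests a similar statement for every short-range model in the plane. We show that this is false. We construct a translation invariant, finite-range interaction on $\Z^2$, with finitely many spin values and no hard constraints, whose periodic Gibbs states are the mixtures of two rapidly mixing phases, and which has a Dobrushin state: a Gibbs state in which these phases are separated by a rigid interface. A variant has a single periodic Gibbs state, which is extremal, and a continuum of non-periodic extremal ones.
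\end{abstract}

\keywords{Gibbs states -- translation invariance -- Dobrushin states -- self-simulating tilings}

\maketitle

\section{Introduction and results}

Let $A$ be a finite set with a distinguished element $0$, and let $q\geq1$. We consider configurations $\omega\in(A\times\Z_q)^{\Z^2}$. The second component of $\omega_u$ is the \textsf{colour} of $u$, denoted by $\sigma_u$. We write $\ul i$ for the constant configuration $(0,i)$, and $(\theta_u\omega)_v=\omega_{u+v}$. A function is \textsf{symmetric} if it is unchanged when the same constant is added to all colours.

A real-valued local function $\Phi$ defines a translation invariant, finite-range interaction, with formal Hamiltonian $\sum_u\Phi\circ\theta_u$ (the inverse temperature is included in $\Phi$). Let $\mu^\omega_\Lambda$ be the associated Gibbs measure in a finite set $\Lambda$ with boundary condition $\omega$, and $\bfZ^\omega_\Lambda$ its partition function. A \textsf{Gibbs state} is a probability measure whose conditional distributions in finite sets are the $\mu_\Lambda^\omega$. The set of Gibbs states is denoted by $\calG(\Phi)$; see~\cite{Geo}. A state is \textsf{periodic} if it is invariant under a subgroup of finite index in $\Z^2$.

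In three dimensions, the low-temperature Ising model has Gibbs states with a rigid interface, as shown by Dobrushin~\cite{Dob}. In two dimensions the interface fluctuates~\cite{Gal}, and Aizenman~\cite{Aiz} and Higuchi~\cite{Hig} proved that every Gibbs state is a mixture of the two pure phases. Coquille and Velenik~\cite{CV} derived a finite-volume version of this theorem directly from the fluctuations of the interface. The theorem has been extended to other planar models with the FKG property~\cite{GH} and to Potts models~\cite{CDIV,GM}. For general finite-range interactions on $\Z^2$, Dobrushin and Shlosman~\cite{DS} proved that all Gibbs states are periodic in the low-temperature regime of Pirogov--Sinai theory. In that regime, uniqueness among periodic states implies uniqueness in any dimension~\cite{LM}.

These results support the general conjecture, recorded in~\cite[Section~1.3]{CDIV}, that a two-dimensional model has finitely many extremal Gibbs states, all periodic. The conjecture has two parts.
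\begin{itemize}
\item There is no non-periodic \emph{bulk} order. This is the quasicrystal problem. Such order is known to occur in dimension three with exponentially decaying interactions~\cite{vEMZ}, and in dimension four with finite range~\cite{MT}. In dimension two, natural candidates are the space-time histories of the automaton of G\'acs~\cite{Gac}, which are Gibbs states by~\cite{GKLM}.
\item When the bulk phases are periodic and finite in number, there are no further Gibbs states. In particular, no interface between them is rigid. This is the general form of the Aizenman--Higuchi theorem.
\end{itemize}
We disprove the second statement. To our knowledge, no counterexample to it was known.

\begin{theorem}\label{thm_main}
Let $q\geq1$ and $0<\eps<1/4$. There exist a finite set $A$ and a symmetric local function $\Phi$ with the following properties.
\begin{enumerate}
\item[(i)] $\calG(\Phi)$ contains translation invariant states $\nu_i$, $i\in\Z_q$, with $\nu_i(\sigma_0=i)\geq1-\eps$. Every periodic Gibbs state is a convex combination of the $\nu_i$.
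\item[(ii)] $\calG(\Phi)$ contains a continuum of mutually singular states, none of which is invariant under a non-zero translation.
\item[(iii)] One of the latter, $\mu^{\rm D}$, satisfies
\[
\mu^{\rm D}(\sigma_u=1)\geq1-\eps\ \text{ if }u_2\geq0,\qquad
\mu^{\rm D}(\sigma_u=0)\geq1-\eps\ \text{ if }u_2<0.
\]
\item[(iv)] The $\nu_i$ and the states in \textup{(ii)} are extremal. For each of them, each local function $\psi$, and each bounded function $\psi'$ of the spins at distance more than $r\geq1$ from a site $u$,
\[
|\Cov(\psi\circ\theta_u,\psi')|\leq C_\psi\|\psi'\|_\infty\, e^{-\frac12(\log r)^2}.
\]
\end{enumerate}
\end{theorem}

Distances refer to the norm fixed in Section~\ref{sec_proof}. For $q=1$, the theorem shows that a planar model with a unique periodic Gibbs state, whose correlations decay faster than any power, can have other Gibbs states. For $q=2$, the colours are Ising spins and $\mu^{\rm D}$ is a Dobrushin state. The finite-volume error, which is essentially of order $n^{-1/2}$ for the Ising model~\cite{CV}, then does not tend to zero. Set $\Lambda_n=\{-n,\dots,n\}^2$.

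\begin{corollary}\label{cor_finite}
Let $q=2$. There is a local function $\psi$ such that, for every $n\geq1$, some boundary condition $\omega$ satisfies
\[
\inf_{\alpha\in[0,1]}\bigl|\mu^\omega_{\Lambda_n}(\psi)-\alpha\nu_0(\psi)-(1-\alpha)\nu_1(\psi)\bigr|\geq\tfrac12 .
\]
\end{corollary}

This is not caused by a vanishing surface tension. For a unit vector $\vec n$, let $\omega^{\vec n}$ be equal to $\ul1$ on $\{u\cdot\vec n\geq0\}$ and to $\ul0$ elsewhere.

\begin{proposition}\label{prop_tension}
For $q=2$, the function $\Phi$ in Theorem~\ref{thm_main} can be chosen so that, for every $\vec n$,
\[
\liminf_{n\to\infty}\,-\frac1n\log\frac{\bfZ^{\omega^{\vec n}}_{\Lambda_n}}{\bfZ^{\ul0}_{\Lambda_n}}>0 .
\]
\end{proposition}

\section{Remarks and open problems}

\paragraph{\bf The mechanism}
A local rule forces the sites with a non-zero $A$-component to form a self-similar set, similar to a Sierpi\'nski carpet. The carpet has zero density, so translation invariant states do not see it. Its cut-sets nevertheless grow with the scale, and this makes it rigid at low temperature. The interface is pinned along a line of the carpet. Away from the carpet, $\mu^{\rm D}$ is close to $\nu_1$ above that line and to $\nu_0$ below it; see~\eqref{eq_local}.

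\smallskip
\paragraph{\bf The main difficulty}
A piece of carpet of diameter $R$ has many more than $R$ sites, while removing it costs at most $O(R)$. Its free energy per site must therefore be \emph{exactly} that of the vacuum, whatever pattern it carries. We show that this amounts to finitely many conditions, and we meet them by adding a small local counterterm. The holes of the carpet are triangles, all with the same orientation. With square holes, two unrelated carpets could face each other across a strip of any width, and each width would add a condition.

\smallskip
\paragraph{\bf Origin of the tools}
Self-simulation and the classification of errors into islands are due to G\'acs~\cite{Gac}. We use them in the form given for tilings by Durand, Romashchenko and Shen~\cite{DRS}, who treat independent errors. The count of islands follows Fr\"ohlich and Spencer~\cite{FS}. The reduction to finitely many conditions is a quantitative form of the finite dimensionality of the cohomology of substitution tilings~\cite{AP,Sad}. The relevance of pattern frequencies to the stability of non-periodic structures has been stressed by Mi\k{e}kisz~\cite{Mie}. A scale-by-scale expansion for another two-dimensional model appears in~\cite{BDLT}.

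\smallskip
\paragraph{\bf Limitations}
The set $A$ is very large, and the counterterm depends on the temperature, as the fields do on a coexistence line in Pirogov--Sinai theory. We do not know whether the conclusions of Theorem~\ref{thm_main} can hold on an open set of symmetric interactions, or for an interaction satisfying the FKG lattice condition. We have not optimized the rate in~(iv), and we do not expect it to be exponential.

\section{Proof of the main result}\label{sec_proof}

We first list the properties of the local rule, whose construction is postponed to Appendix~\ref{appendix}. We then sum out the violations of the rule one scale at a time, and choose the counterterm so that this can be done at all scales.

For $p\in\mathbb R^2$, set $\ell_1(p)=p_1$, $\ell_2(p)=p_2$, $\ell_3(p)=-p_1-p_2$ and $|p|=\max_i|\ell_i(p)|$. Let $B_r(u)$ be the closed ball for this norm, and $B_r=B_r(0)$. A function has \textsf{radius} $r$ if it depends only on the spins in $B_r$.

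\subsection{A sparse and robust local rule}
A \textsf{rule} is a translation invariant compatibility relation between neighbouring spins. A site that is incompatible with one of its neighbours is an \textsf{error}. Let $E(\omega)$ be the set of errors, and $X=\{\omega:E(\omega)=\varnothing\}$.

\begin{proposition}\label{prop_rule}
There exist a finite set $A$, a symmetric rule and an integer $C_0\geq2$ such that the following hold for all $r\geq1$.
\begin{enumerate}
\item[(a)] A configuration without errors in $B_{C_0r}$ agrees on $B_r$ with an element of $X$. The elements of $X$ have at most $C_0r^2$ restrictions to $B_r$.
\item[(b)] Each $\ul i$ belongs to $X$. The proportion of sites $u\in B_R$ such that $x$ agrees on $B_r(u)$ with some $\ul i$ tends to $1$ as $R\to\infty$, uniformly in $x\in X$.
\item[(c)] If $E(\omega)\cap B_{C_0^2r}\subset B_r$, then $\omega$ can be modified inside $B_{C_0r}$ so as to have no error in $B_{C_0^2r}$. Two configurations without errors in $B_{C_0^2r}$ that agree outside $B_{C_0r}$ are equal.
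\item[(d)] There are a finite-dimensional space $V$ of symmetric local functions and a linear map $\Pi$ from the symmetric local functions to $V$, such that each symmetric $\psi$ of radius $r$ can be written as
\[
\psi=\Pi\psi+\sum_{i=1,2}(F_i-F_i\circ\theta_{-e_i})+g .
\]
Here the $F_i$ are local, $g$ has radius $C_0r$ and vanishes when there is no error in $B_{C_0r}$, and $\|\Pi\psi\|_\infty+\|g\|_\infty\leq C_0r^{C_0}\|\psi\|_\infty$.
\item[(e)] In each $x\in X$, the colour is constant on each side of some horizontal line. There is $x^{\rm D}\in X$ with colours $\mathbf 1_{\{u_2\geq0\}}$. The set $X$ contains a continuum of elements with no non-zero period.
\end{enumerate}
\end{proposition}

We shall prove Theorem~\ref{thm_main} for
\begin{equation}\label{eq_Phi}
\Phi=\beta\,\mathbf 1_{\{0\in E\}}+J\bigl(\mathbf 1_{\{\sigma_0\neq\sigma_{e_1}\}}+\mathbf 1_{\{\sigma_0\neq\sigma_{e_2}\}}\bigr)+f,
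\end{equation}
where $\beta$ is large, $J\geq0$ is arbitrary, and $f=f_{\beta,J}\in V$ satisfies $\|f\|_\infty\leq1$. Below, the constants $C,C_1$ depend only on the rule, and the threshold for $\beta$ depends only on the rule and on $\eps$.

\subsection{Errors can be removed scale by scale}
Set $\lambda=4C_0^2$, $L=10\lambda$ and $L_k=L^k$. Let $K$ be a large integer and $m=L^{K+2}$. We work on the torus $\T=\Z^2/m\Z^2$, with configuration space $\Omega$. All estimates are uniform in $K$.

A \textsf{$k$-island} of a set $E\subset\T$ is a non-empty subset $\gamma$ of diameter at most $L_k$, at distance more than $\lambda L_k$ from $E\setminus\gamma$. Its \textsf{anchor} is its first point in lexicographic order (in a lift to $\Z^2$). Distinct $k$-islands are at distance more than $\lambda L_k$ from each other. We call $E$ \textsf{$k$-clustered} if it has no $j$-island with $j<k$. In that case,
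\begin{equation}\label{eq_cluster}
|E\cap B_{L_j/4}(u)|\geq2^j\qquad\text{for all $u\in E$ and $j\leq k$.}
\end{equation}
Indeed, for $j<k$ the set $E\cap B_{L_j/2}(u)$ is not a $j$-island, so some $v\in E$ satisfies $L_j/2<|u-v|\leq(\lambda+1)L_j$. The balls of radius $L_j/4$ around $u$ and $v$ are disjoint and lie in $B_{L_{j+1}/4}(u)$, and~\eqref{eq_cluster} follows by induction.

Let $\Omega_k$ be the set of $\omega\in\Omega$ such that $E(\omega)$ is $k$-clustered, so that $\Omega_0=\Omega$. Fix $k<K$ and write $Z_u=B_{C_0L_k}(u)$. By~(c), a $k$-island of $E(\omega)$ with anchor $u$ can be removed by a unique modification of $\omega$ in $Z_u$. Let $R_k\omega$ be obtained by removing all $k$-islands in this way. This creates no new $j$-island with $j\leq k$, so $R_k$ maps $\Omega_k$ into $\Omega_{k+1}$. We set
\[
\omega^0=\omega,\qquad \omega^{k+1}=R_k\omega^k .
\]
The spin $(R_k\omega)_v$ depends only on $\omega$ in $B_{L_{k+1}/5}(v)$. Hence $\omega^k_v$ depends only on $\omega$ in $B_{L_k/4}(v)$.

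We now describe the inverse operation. For $\zeta\in\Omega$ and a pattern $\xi$ on $Z_u$, let $\zeta^\xi$ be obtained by writing $\xi$ on $Z_u$. We call $\xi$ an \textsf{insertion} for $\zeta$ at $u$ if $E(\zeta^\xi)=E(\zeta)\sqcup\gamma$, where $\gamma$ is $k$-clustered and is a $k$-island of $E(\zeta^\xi)$ with anchor $u$. We then set $|\xi|=|\gamma|$. This condition depends only on $\zeta$ in $B_{L_{k+1}}(u)$, and implies that $\zeta$ has no error in $B_{\lambda L_k}(u)$.

Consider families $\eta=(\eta_u)_{u\in\T}$, where $\eta_u$ is either $\varnothing$ or a pattern on $Z_u$. Let $\zeta\oplus\eta$ be obtained by writing all these patterns on $\zeta$, a site covered by several patterns being left unchanged. We call $\eta$ \textsf{admissible} for $\zeta$ if its patterns are insertions for $\zeta$ whose islands are at distance more than $\lambda L_k$ from one another.

\begin{lemma}\label{lem_fibre}
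For $\zeta\in\Omega_{k+1}$, the map $\eta\mapsto\zeta\oplus\eta$ is a bijection from the admissible families onto $\{\omega\in\Omega_k:R_k\omega=\zeta\}$.
\end{lemma}

\begin{proof}
If a set is a union of parts at distance more than $\lambda L_k$ from one another, then its $j$-islands, $j\leq k$, are those of the parts. So, for $\eta$ admissible, $\zeta\oplus\eta$ belongs to $\Omega_k$ and its $k$-islands are exactly the inserted ones. By the uniqueness in~(c), removing them gives back $\zeta$. The inverse map records the restrictions of $\omega$ to the sets $Z_u$, where $u$ runs over the anchors.
\end{proof}

\begin{lemma}\label{lem_entropy}
There is $C_1$ with the following properties. The number of insertions for $\zeta$ at $u$ with $|\xi|=p$ is at most $e^{C_1p}$, and is zero if $p<2^k$. The number of $\omega\in\Omega_k$ with $p$ errors is at most $\exp\bigl(C_1p+C_1(k+1)m^2L_k^{-2}\bigr)$.
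\end{lemma}

\begin{proof}
Let $\omega\in\Omega_k$ have $p$ errors. For $j\leq k$, a \textsf{$j$-square} is a square of the grid of mesh $L_j$. Call it bad if it is within distance $2C_0L_j$ of an error. By~\eqref{eq_cluster}, an $L_j$-separated set of errors has at most $2^{-j}p$ points, so there are at most $C2^{-j}p$ bad $j$-squares. By~(a), a $j$-square that is not bad carries one of at most $CL_j^2$ patterns.

Describe $\omega$ as follows, starting with the $k$-squares. Say whether the square is bad. If it is not, give its pattern. If it is, describe its $L^2$ subsquares in the same way, or give its spin when $j=0$. If there are $M$ initial squares, this takes at most
\[
C(k+1)M+C\sum_{j\geq0}(j+1)2^{-j}p
\]
bits, which proves the last claim. For an insertion, $p\geq2^k\geq k+1$ by~\eqref{eq_cluster}. We describe $\zeta^\xi$ only in the $M\leq C$ $k$-squares meeting $Z_u$. There, only the errors in $\gamma$ can make a square bad.
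\end{proof}

\subsection{Islands remain costly after renormalization}
Let $\rho(r)=\log^2(e+r)-1$ and $\rho(v)=\rho(|v|)$. The function $\rho$ is increasing and concave and vanishes at $0$, so it is subadditive. For $a:\T\to[0,\infty)$, set $|a|_\alpha=\sum_ve^{\alpha\rho(v)}a(v)$; then $|a*a'|_\alpha\leq|a|_\alpha|a'|_\alpha$. For a function $\psi$ on $\Omega$, let $\delta\psi(v)$ be the largest change in $\psi$ caused by modifying the spin at $v$. We set
\[
\|\psi\|_\alpha=\|\psi\|_\infty+|\delta\psi|_\alpha\quad(1\leq\alpha\leq2),\qquad \sfS\psi=\sum_{u\in\T}\psi\circ\theta_u .
\]
We view elements of $\Omega$ as periodic configurations. We view functions on $\Omega$ as local functions on $\Z^2$, by lifting each site of $\T$ to a site of minimal norm. Thus $\Pi$ acts on symmetric functions on $\Omega$.

The next lemma says that, once $\Pi\varphi$ has been subtracted, an energy density $\varphi$ is felt only at the errors.

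\begin{lemma}\label{lem_flat}
Let $\varphi$ be symmetric and $G=\sfS(\varphi-\Pi\varphi)$. Then $\|\Pi\varphi\|_\infty\leq C\|\varphi\|_1$. Moreover, for all $\omega,\zeta\in\Omega$ and every insertion $\xi$ for $\zeta$,
\[
|G(\omega)|\leq C\|\varphi\|_1|E(\omega)|,\qquad |G(\zeta^\xi)-G(\zeta)|\leq C\|\varphi\|_1|\xi| .
\]
\end{lemma}

\begin{proof}
Average $\varphi$ uniformly over the spins outside $B_{2^j}$, and take differences in $j$. This gives a finite decomposition $\varphi=\sum_{j\geq0}\psi_j$, where $\psi_j$ is symmetric, has radius $2^j$, and satisfies $\|\psi_j\|_\infty\leq Ce^{-\rho(2^{j-1})}\|\varphi\|_1$. These bounds decay faster than any power of $2^{-j}$. Applying~(d) to each $\psi_j$, we obtain the bound on $\Pi\varphi$, and functions $g_j$ of radius $r_j=C_02^j$ with
\[
G=\sum_j\sfS g_j,\qquad \sum_jr_j^2\|g_j\|_\infty\leq C\|\varphi\|_1 .
\]
At most $Cr_j^2|E(\omega)|$ terms of $\sfS g_j(\omega)$ are non-zero. This proves the bound on $G(\omega)$.

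For the last bound, it suffices to show that at most $Cr_j^2|\xi|$ terms of $\sfS g_j$ differ between $\zeta$ and $\zeta^\xi$. Such a term is indexed by a site within distance $r_j$ of $Z_u$, which settles the case $r_j>L_k$. If $r_j\leq L_k$, such a term vanishes for $\zeta$, which has no error in $B_{\lambda L_k}(u)$. It also vanishes for $\zeta^\xi$, unless its index is within distance $r_j$ of the inserted island.
\end{proof}

Set $\alpha_k=1+1/(k+1)$ and $\eps_k=\exp(-\beta2^{k-1})$. Let $\calN(\omega)$ be the number of bonds of $\T$ whose endpoints have different colours. We consider Hamiltonians of the form
\begin{equation}\label{eq_H}
H=\beta|E|+J\calN+\sfS(\varphi-\Pi\varphi+f),\qquad \|\varphi\|_{\alpha_k}\leq1,\quad \|f\|_\infty\leq L_k^{-2},
\end{equation}
with $\varphi$ symmetric and $f\in V$. For any $\zeta\in\Omega$, define a probability measure on admissible families, and an operator commuting with translations, by
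\[
Q_\zeta(\eta)=\frac1{\bfZ_\zeta}e^{-H(\zeta\oplus\eta)+H(\zeta)},\qquad T\psi(\zeta)=Q_\zeta\bigl[\psi(\zeta\oplus\eta)\bigr].
\]

\begin{lemma}\label{lem_step}
For $\beta$ large, the following hold for all $k<K$ and all $H$ as in~\eqref{eq_H}.
\begin{enumerate}
\item[(i)] For every site $v$, the $Q_\zeta$-probability that $(\zeta\oplus\eta)_v\neq\zeta_v$ is at most $\eps_k^{1/2}$. In particular, $Q_\zeta|\psi(\zeta\oplus\eta)-\psi(\zeta)|\leq\eps_k^{1/2}\|\psi\|_1$.
\item[(ii)] $-\log\bfZ_\zeta=\sfS\chi(\zeta)$, where $\chi$ is symmetric, depends continuously on $(\varphi,f)$, and satisfies $\|\chi\|_{\alpha_{k+1}}\leq\eps_k^{1/2}$.
\item[(iii)] There is an even function $a$ with $|a|_1\leq\eps_k^{1/2}$ such that $\delta(T\psi)\leq\delta\psi+a*\delta\psi$ for all $\psi$.
\item[(iv)] There is an even function $a'$ with $|a'|_1\leq e^{C(k+1)^2}$ such that, if the $\eta_u$ are revealed one at a time, the increment at $u$ of the Doob martingale of $\psi(\zeta\oplus\eta)$ is bounded by $(a'*\delta\psi)(u)$.
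\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the cost of an insertion.}
Let $\xi$ be an insertion for an arbitrary $\zeta$ at $u$. By~(a) and~(e), the colours of $\zeta$ in $B_{C_0L_k+1}(u)$ are constant on each side of a horizontal line. A column of $Z_u$ whose two outer neighbours have different colours always contains a disagreeing bond. Hence $\calN(\zeta^\xi)\geq\calN(\zeta)$. The term $\sfS f$ changes by at most $CL_k^2\|f\|_\infty\leq C$. By Lemma~\ref{lem_flat},
\[
H(\zeta^\xi)-H(\zeta)\geq(\beta-C)|\xi| .
\]
By Lemma~\ref{lem_entropy}, for $\beta$ large,
\begin{equation}\label{eq_peierls}
\sum_\xi e^{-(\beta-C)|\xi|}\leq\sum_{p\geq2^k}e^{-(\beta-C-C_1)p}\leq\eps_k .
\end{equation}

Let $\pi_u(\cdot\,|\,\zeta)$ be the probability measure giving weight $1$ to $\varnothing$ and weight $e^{-H(\zeta^\xi)+H(\zeta)}$ to each insertion $\xi$ for $\zeta$ at $u$. Let $\eta^{(u)}$ be $\eta$ with $\eta_u$ replaced by $\varnothing$. If $\eta^{(u)}$ is admissible and $\eta_u\neq\varnothing$, then $\eta$ is admissible exactly when $\eta_u$ is an insertion for $\zeta\oplus\eta^{(u)}$. So $\pi_u(\cdot\,|\,\zeta\oplus\eta^{(u)})$ is a version, defined for all $\eta$, of the conditional law of $\eta_u$ under $Q_\zeta$. In particular $Q_\zeta(\eta_u\neq\varnothing)\leq\eps_k$. This gives~(i), since $|Z_u|\eps_k\leq\eps_k^{1/2}$.

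\smallskip
\emph{Step 2: dependence on the background.}
Change $\zeta$ at one site $v$. By~\eqref{eq_peierls}, $\pi_0(\cdot\,|\,\zeta)$ changes by at most $\eps_k$ in total variation.

Suppose that $|v|>L_{k+1}$. Then the set of insertions at $0$ is unchanged, and so is the contribution of $\beta|E|+J\calN$ to their cost. The function $\Psi=\varphi-\Pi\varphi+f$ satisfies $|\delta\Psi|_{\alpha_k}\leq C$. Every site $w$ is at distance at least $|v|/3$ from $v$ or from $Z_0$. In the first case, we bound the contribution of $\Psi\circ\theta_w$ to the change of cost by twice its oscillation at $v$. In the second case, we use twice its oscillation on $Z_0$. Summing over $w$, each cost changes by at most $CL_k^2e^{-\alpha_k\rho(|v|/3)}$. Using~\eqref{eq_peierls} again, $\pi_0(\cdot\,|\,\zeta)$ changes by at most
\[
\kappa(v)=\begin{cases}\eps_k&\text{if }|v|\leq L_{k+1},\\ C\eps_kL_k^2\,e^{-\alpha_k\rho(|v|/3)}&\text{otherwise.}\end{cases}
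\]
With $s=\log(e+|v|)$, we have
\[
\alpha_{k+1}\rho(|v|)-\alpha_k\rho(|v|/3)\leq Cs-\frac{s^2}{(k+2)^2}\leq-3s+C(k+1)^2 .
\]
Therefore $|\kappa|_{\alpha_{k+1}}\leq\eps_ke^{C(k+1)^2}$.

\smallskip
\emph{Step 3: comparison.}
Let $z=\mathbf 1_{Z_0}$, so that $|z|_2\leq e^{C(k+1)^2}$. Changing $\eta_u$ modifies $\zeta\oplus\eta$ only in $Z_u$. The results of Section~\ref{sec_dob} thus apply with $c=\kappa*z$. For $\beta$ large, $|c|_{\alpha_{k+1}}\leq1/2$, so $d=\sum_{j\geq0}c^{*j}$ satisfies $|d|_{\alpha_{k+1}}\leq2$. The oscillation of $\eta\mapsto\psi(\zeta\oplus\eta)$ at $u$ is at most $(z*\delta\psi)(u)$. This gives~(iv) with $a'=d*z$.

Changing $\zeta$ at $v$ modifies $\zeta\oplus\eta$ at most at $v$, and the conditional law of $\eta_u$ by at most $\kappa(u-v)$. So~\eqref{eq_dob} gives~(iii) with $a=\kappa*d*z$.

For~(ii), let $Q^t_\zeta$ be the measure in which each insertion has an extra weight $t\in(0,1]$. Differentiating the logarithm of its partition function in $t$, we get $-\log\bfZ_\zeta=\sfS\chi(\zeta)$ with
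\[
\chi(\zeta)=-\int_0^1Q^t_\zeta(\eta_0\neq\varnothing)\,\frac{dt}t .
\]
Steps 1 and 2 hold for $Q_\zeta^t$ with $t\eps_k$ and $t\kappa$ in place of $\eps_k$ and $\kappa$. Hence $\|\chi\|_\infty\leq\eps_k$ and, by~\eqref{eq_dob}, $\delta\chi\leq d*\kappa$.
\end{proof}

\subsection{Choice of the counterterm}

\begin{lemma}\label{lem_tuning}
For $\beta$ large and every $K$, there are Hamiltonians $H_0,\dots,H_K$, where $H_k$ has the form~\eqref{eq_H} with parameters $(\varphi_k,f_k)$ and $\varphi_0=0$, such that
\[
\sum_{\omega\in\Omega_k:\,R_k\omega=\zeta}e^{-H_k(\omega)}=e^{-H_{k+1}(\zeta)}\qquad\text{for all $k<K$ and $\zeta\in\Omega_{k+1}$.}
\]
\end{lemma}

\begin{proof}
Take any $f_0,\dots,f_{K-1}\in V$ with $\|f_k\|_\infty\leq L_k^{-2}$, and set $f_K=0$. Define recursively $\varphi_{k+1}=\varphi_k+\chi_k$, where $\chi_k$ is given by Lemma~\ref{lem_step} for the parameters $(\varphi_k,f_k)$. This is allowed, because $\|\varphi_k\|_{\alpha_k}\leq\sum_j\eps_j^{1/2}\leq1$. Now set
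\[
f_k'=-\sum_{j=k}^{K-1}\Pi\chi_j .
\]
By Lemma~\ref{lem_flat}, $\|f'_k\|_\infty\leq C\sum_{j\geq k}\eps_j^{1/2}\leq L_k^{-2}$. So $(f_k)\mapsto(f_k')$ maps a compact convex subset of $V^K$ continuously into itself, and Brouwer's theorem gives a fixed point. At this point $f_{k+1}=f_k+\Pi\chi_k$, that is, $H_{k+1}=H_k+\sfS\chi_k$. The claim follows from Lemmas~\ref{lem_fibre} and~\ref{lem_step}(ii).
\end{proof}

Let $\PP$ be the probability measure on $\Omega$ proportional to $e^{-H_0}$. It is the torus Gibbs measure of~\eqref{eq_Phi} with $f=f_0$. Under $\PP$, the law of $\omega^k$ is proportional to $e^{-H_k}$ on $\Omega_k$. Given $\omega^{k+1}=\zeta$, the configuration $\omega^k$ is distributed as $\zeta\oplus\eta$, with $\eta$ drawn from the measure $Q_\zeta$ of $H_k$. Let $T_k$ be the corresponding operator. For a function $\psi$ we write $\psi_k=T_{k-1}\cdots T_0\psi$, so that $\PP[\psi\,|\,\omega^k]=\psi_k(\omega^k)$. By Lemma~\ref{lem_step}(iii), there are even functions $A_k$ such that
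\begin{equation}\label{eq_psik}
\delta\psi_k\leq A_k*\delta\psi,\qquad|A_k|_1\leq2,\qquad\|\psi_k\|_1\leq2\|\psi\|_1 .
\end{equation}
From now on, $K\to\infty$ along a subsequence on which $f_0$ converges. Its limit is the counterterm $f$ in~\eqref{eq_Phi}.

\subsection{Proof of Theorem~\ref{thm_main} and Corollary~\ref{cor_finite}}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
\emph{Step 1: a Gibbs state for each $x\in X$.}
Restrict $x$ to $[-m/2,m/2)^2$, view the result as an element of $\Omega$, and apply $R_{K-1}\cdots R_0$. We obtain $\zeta\in\Omega_K$, which agrees with $x$ on $B_{m/4}$ and has no error there. Let $\PP^x=\PP(\cdot\,|\,\omega^K=\zeta)$, and let $\mu_x$ be a subsequential local limit of $\PP^x$. For $x=\ul i$ we have $\zeta=\ul i$, so $\nu_i=\mu_{\ul i}$ is translation invariant. We pass to a subsequence along which these $q$ limits exist, and take all other limits along further subsequences.

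We check that $\mu_x\in\calG(\Phi)$. Fix a site $u$. By Lemma~\ref{lem_step}(i),
\[
\PP^x(\omega^{K-1}\neq\zeta)\leq m^2\eps_{K-1}^{1/2}\longrightarrow0 .
\]
Suppose that $\omega^{K-1}=\zeta$, and let $\tilde\omega$ differ from $\omega$ only at $u$. Then $\tilde\omega^{K-1}$ agrees with $\zeta$ outside $B_{L_{K-1}/4}(u)$. Its additional errors, if any, form its only $(K-1)$-island. So $\tilde\omega^K$ has the same errors as $\zeta$ and agrees with $\zeta$ outside $B_{2C_0L_{K-1}}(u)$. By~(c), $\tilde\omega^K=\zeta$.

Thus, with probability tending to $1$, all modifications of $\omega$ at $u$ belong to the conditioning event. When this happens, the conditional law of $\omega_u$ given the other spins is the same under $\PP^x$ as under $\PP$. Since $f_0\to f$, the measure $\mu_x$ has the single-site conditional distributions prescribed by $\Phi$. These are positive, so $\mu_x\in\calG(\Phi)$ by~\cite[Theorem~1.33]{Geo}.

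\smallskip
\emph{Step 2: proof of \textup{(ii)} and \textup{(iii)}.}
The maps $\omega\mapsto\omega^k$ are local, so they are also defined on $\Z^2$, where they commute with translations. By Lemma~\ref{lem_step}(i),
\begin{equation}\label{eq_close}
\mu_x(\omega^k_u\neq x_u)\leq\sum_{j\geq k}\eps_j^{1/2}\qquad\text{for all $u$ and $k$.}
\end{equation}
By the Borel--Cantelli lemma, $\omega^k\to x$ pointwise, $\mu_x$-almost surely. Hence the $\mu_x$ are mutually singular, and $\mu_x$ can be invariant under $\theta_u$ only if $\theta_ux=x$. With~(e), this proves~(ii). For $k=0$ and $\beta$ large, the bound in~\eqref{eq_close} is at most $\eps$. This proves~(iii) with $\mu^{\rm D}=\mu_{x^{\rm D}}$, and also $\nu_i(\sigma_0=i)\geq1-\eps$.

Since $\PP^x(\psi\circ\theta_u)=\psi_K(\theta_u\zeta)$, we also obtain from~\eqref{eq_psik} that
\begin{equation}\label{eq_local}
|\mu_x(\psi\circ\theta_u)-\nu_i(\psi)|\leq2\|\psi\|_1e^{-\rho(r)}\qquad\text{if $x=\ul i$ on $B_r(u)$.}
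\end{equation}

\smallskip
\emph{Step 3: proof of \textup{(iv)}.}
The estimates below are uniform in the conditioning, so we may take $u=0$. Let $\psi'$ be a local function of the spins outside $B_r$. Under $\PP^x$,
\[
\Cov(\psi,\psi')=\sum_{k<K}\PP^x\Bigl[\Cov\bigl(\psi_k(\omega^k),\psi_k'(\omega^k)\,\big|\,\omega^{k+1}\bigr)\Bigr].
\]
By Lemma~\ref{lem_step}(i), the $k$-th conditional covariance is at most $4\eps_k^{1/2}\|\psi\|_1\|\psi'\|_\infty$ in absolute value. By Lemma~\ref{lem_step}(iv) and the orthogonality of martingale increments, it is also at most
\begin{align*}
\sum_u(a'*\delta\psi_k)(u)\,(a'*\delta\psi_k')(u)
&\leq\sum_{|v|>r}\delta\psi'(v)\,(A_k*a'*a'*A_k*\delta\psi)(v)\\
&\leq e^{C(k+1)^2}e^{-\rho(r)}\|\psi\|_1\|\psi'\|_\infty .
\end{align*}
Take the geometric mean of the two bounds and sum over $k$. This gives
\[
|\Cov(\psi,\psi')|\leq C\|\psi\|_1\|\psi'\|_\infty e^{-\rho(r)/2}.
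\]
The bound passes to $\mu_x$, and extends to bounded measurable $\psi'$ by approximation. It shows that tail events are independent of local functions. So $\mu_x$ has a trivial tail, and is extremal by~\cite[Theorem~7.7]{Geo}.

\smallskip
\emph{Step 4: a large deviation bound.}
Let $\psi$ be local with $\|\psi\|_\infty\leq1$, let $M=\max_i\nu_i(\psi)$, and let $s>0$. We claim that there is $c>0$ such that, for $K$ large,
\begin{equation}\label{eq_LD}
\PP\bigl(\sfS\psi\geq(M+7s)m^2\bigr)\leq e^{-cm^2}.
\end{equation}
Choose $r\geq1$ with $2\|\psi\|_1e^{-\rho(r)}\leq s$. Call $u$ \textsf{pure} in a configuration if the latter agrees on $B_r(u)$ with some $\ul i$. By~(a) and~(b), averaging over the translates of a large ball, there is $C'=C'(r,s)$ such that every $\omega\in\Omega$ has at most $sm^2+C'|E(\omega)|$ sites that are not pure. We now fix $k$ large, independently of $K$, and make three observations.

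First, $\psi_K(\ul i)\to\nu_i(\psi)$, and $\|\psi_K-\psi_k\|_\infty\leq2\|\psi\|_1\sum_{j\geq k}\eps_j^{1/2}$ by Lemma~\ref{lem_step}(i). So, for $k$ and $K$ large, \eqref{eq_psik} gives $\psi_k\circ\theta_u\leq M+2s$ whenever $u$ is pure.

Second, by Lemma~\ref{lem_flat}, $H_k\geq(\beta-C)|E|-m^2L_k^{-2}$ and $H_k(\ul0)\leq m^2L_k^{-2}$. Let $t_k=(C_1(k+1)+2)L_k^{-2}$. For $\beta$ large, Lemma~\ref{lem_entropy} gives $\PP(|E(\omega^k)|=p)\leq e^{-p+t_km^2}$, and therefore
\[
\PP\bigl(|E(\omega^k)|\geq2t_km^2\bigr)\leq2e^{-t_km^2}.
\]
Take $k$ so large that $2C't_k\leq s$. Outside this event, $\omega^k$ has at most $2sm^2$ sites that are not pure, so $\sfS\psi_k(\omega^k)\leq(M+6s)m^2$.

Third, let $j<k$. Given $\omega^{j+1}$, the difference $\sfS\psi_j(\omega^j)-\sfS\psi_{j+1}(\omega^{j+1})$ is a sum of $m^2$ martingale increments. Since $\delta(\sfS\psi_j)\leq2\|\psi\|_1$ everywhere, Lemma~\ref{lem_step}(iv) bounds these increments independently of $K$. By Azuma's inequality, $\sfS\psi(\omega)-\sfS\psi_k(\omega^k)<sm^2$ outside an event of probability exponentially small in $m^2$. This proves~\eqref{eq_LD}.

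\smallskip
\emph{Step 5: proof of \textup{(i)}.}
Let $\mu\in\calG(\Phi)$ be translation invariant. Its marginal on a square of side $m$, viewed as a measure on $\Omega$, has a density with respect to $\PP$ bounded by
\[
\exp\bigl(O(m)+2m^2\|f-f_0\|_\infty\bigr)=e^{o(m^2)} .
\]
So the event in~\eqref{eq_LD} has vanishing probability under this marginal, while the mean of $\sfS\psi$ is $m^2\mu(\psi)+O(m)$. Since $s$ is arbitrary, $\mu(\psi)\leq\max_i\nu_i(\psi)$ for every local $\psi$. By the Hahn--Banach theorem, $\mu$ is a convex combination of the $\nu_i$.

Finally, a periodic Gibbs state is absolutely continuous with respect to the average of its translates, which is such a combination. The density is tail measurable~\cite[Theorem~7.7]{Geo}, hence almost surely constant under each $\nu_i$. The periodic state is therefore a convex combination of the $\nu_i$ as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_finite}]
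Let $\psi=\mathbf 1_{\{\sigma_0=1\}}-\mathbf 1_{\{\sigma_{-e_2}=1\}}$. Then $\nu_0(\psi)=\nu_1(\psi)=0$, while $\int\mu_{\Lambda_n}^\omega(\psi)\,d\mu^{\rm D}(\omega)=\mu^{\rm D}(\psi)\geq1-2\eps>1/2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_tension}}
Under the boundary condition $\omega^{\vec n}$, the colours have an open Peierls contour $\Gamma$, with fixed endpoints and length $|\Gamma|\geq n$. Exchange the two colours on the side of $\Gamma$ where the boundary condition is $\ul1$. For given $\Gamma$, this is an injective map into the configurations with boundary condition $\ul0$. It removes the disagreeing bonds that cross $\Gamma$ and creates no new ones. The other terms of~\eqref{eq_Phi} are symmetric, so they change only within a bounded distance of $\Gamma$. Since $\|f\|_\infty\leq1$ for every $J$, the energy decreases by at least $(J-C(\beta+1))|\Gamma|-O(1)$. There are at most $4^l$ contours of length $l$, so it suffices to take $J>C(\beta+1)+\log4$.\qed

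\appendix
\section{Some tools}\label{appendix}

We first recall Dobrushin's comparison theorem. The rest of the appendix proves Proposition~\ref{prop_rule}.

\subsection{Dobrushin's comparison theorem}\label{sec_dob}
Let $Q,Q'$ be probability measures on a product of finite sets indexed by $\T$. Fix versions, defined everywhere, of their single-coordinate conditional laws. Suppose that changing the coordinate $u'$ changes the law at $u$ for $Q$ by at most $c(u-u')$ in total variation, where $c$ is even and $\sum_uc(u)<1$. Suppose also that the laws at $u$ for $Q$ and $Q'$ always differ by at most $e(u)$. Then, with $d=\sum_{j\geq0}c^{*j}$,
\begin{equation}\label{eq_dob}
|Q(F)-Q'(F)|\leq\sum_u\delta F(u)\,(d*e)(u);
\end{equation}
see~\cite[Theorem~8.20]{Geo}. No positivity is needed here. Indeed, couple the two heat-bath dynamics optimally at each update, start from $Q\otimes Q'$, and take a Ces\`aro limit. The probabilities of disagreement then satisfy $p\leq e+c*p$.

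Now reveal the coordinates under $Q$ one at a time. Apply the same bound to the two laws of the unrevealed coordinates given two values of the coordinate $u$, with $e=c(\cdot-u)$. This shows that the increment at $u$ of the Doob martingale of $F$ is bounded by $\delta F(u)+(c*d*\delta F)(u)=(d*\delta F)(u)$.

\subsection{A self-simulating carpet}
The lines $\{\ell_i=t\}$, $t\in\Z$, cut the plane into triangles, called \textsf{cells}. Two cells are neighbours if they share a side. We first define a rule on cells, without colours.

Let $n$ be a large integer and $N=1000n$. The dilates of the cells by the factors $n$ and $N$ are called \textsf{chambers} and \textsf{macro-cells}. A triangle is \textsf{upward} if it has the form $\{\ell_i\geq t_i,\ i=1,2,3\}$. In each macro-cell we select, periodically, an upward chamber closest to the centre, and call it the \textsf{gap}.

Each cell carries a string of $b=2\lceil\log_2N\rceil+O(1)$ bits. The cell is \textsf{blank} if this string is zero, and \textsf{occupied} otherwise. Two blank cells are compatible. The string of an occupied cell consists of three fields, subject to the constraints below. An ill-formed string is incompatible with every string.

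\smallskip
\emph{1. Position.} This is a cell modulo $N\Z^2$, outside the gaps, with the same orientation as the cell that carries it. Occupied neighbours must have the corresponding neighbouring positions. If, according to the position, a neighbour lies in the same macro-cell and outside the gap, then it must be occupied. In the next two items, chambers and macro-cells are located by means of the position.

\smallskip
\emph{2. Vertex labels.} For each of its vertices $p$, the cell records a non-empty set $I\subset\{1,2,3\}$ and a \textsf{wall bit}. The cell must lie in $U=\bigcup_{i\in I}\{\ell_i\leq\ell_i(p)\}$. Each of its two neighbours at $p$ must be occupied if and only if it lies in $U$, and must then record the same label at $p$. The wall bit is $0$ unless $I=\{1,2,3\}$ and $p$ lies on a horizontal line of the grid of macro-cells. The two ends of the horizontal side of the cell have the same wall bit, which we call the wall bit of that side.

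\smallskip
\emph{3. Work field.} This has bounded size, and implements the following device in every chamber other than the gap. Each side of the chamber has $b$ \textsf{ports}, facing those of the adjacent chamber. A port is a cell with an outgoing bit and an incoming bit. The incoming bit must equal the outgoing bit of the facing cell, or $0$ if that cell is blank.

Wires force the three outgoing strings to be one and the same string $s$. They also carry $s$ and the three incoming strings $s_1,s_2,s_3$ to the first row of a square of side $\lfloor n/100\rfloor$ inside the chamber. (A wire is a path of cells holding a common bit, made of boundedly many straight pieces. Boundedly many wires pass through a cell.) The rest of the first row is imposed by the positions. It contains a program $\mathsf P$, the integer $n$, and the place of the chamber in its macro-cell.

The square must hold the space-time diagram of an accepting run of a fixed deterministic Turing machine, encoded by local constraints as in~\cite[Section~2.2]{DRS}. The machine accepts if and only if
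\begin{itemize}
\item $s\neq0$;
\item $s_i=s$ for each side shared with a non-gap chamber of the same macro-cell;
\item for each side on the boundary of the macro-cell, $\mathsf P$, run with parameter $n$, declares $s$ and $s_i$ compatible across such a side.
\end{itemize}
Finally, suppose that a side of the chamber lies on the horizontal side of the macro-cell. The wall bit along it must then equal the wall bit of the horizontal side recorded in $s$. This is checked at the port that emits this bit of $s$. Unused bits are $0$, so the work fields of a chamber are determined by $s,s_1,s_2,s_3$.

\smallskip
The relation just described can be decided from $(\mathsf P,n)$ in time polynomial in $|\mathsf P|+\log n$, by an algorithm that reads $\mathsf P$ but does not run it. By the self-referential construction behind Kleene's recursion theorem~\cite[Section~2.3]{DRS}, there is a program $\mathsf P$ that, for every $n$, decides the relation associated with $(\mathsf P,n)$ itself, in time polynomial in $\log n$. We fix this $\mathsf P$. We then fix $n\geq100$ so large that the wires fit and that the machine always halts within its square.

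Let $X_0$ be the set of configurations of cells without errors. In such a configuration, the sides with wall bit $1$ form complete horizontal lines, called \textsf{walls}.

The vertex labels have two geometric consequences. Any two of the half-planes $\{\ell_i\leq\ell_i(p)\}$ contain a common cell at $p$. So, in the absence of errors, there cannot be two separate arcs of occupied cells around $p$, and
\begin{equation}\label{eq_vertex}
\text{the occupied cells at a vertex $p$ are those in a union of half-planes $\{\ell_i\leq\ell_i(p)\}$.}
\end{equation}
Next, each point $p'$ of an occupied cell is within distance $2/3$ of a vertex $p$ of that cell, and $B_1(p)$ is the union of the six cells at $p$. Hence, for some $i$,
\begin{equation}\label{eq_halfdisc}
B_{1/3}(p')\cap\{\ell_i\leq\ell_i(p')\}\text{ is covered by occupied cells.}
\end{equation}

\subsection{Encoding and decoding}
Wherever a configuration $y$ has no error, define $\Sigma y$ as follows. If the cell $\tau$ is blank, so is the macro-cell $N\tau$. Otherwise, the cells of $N\tau$ outside the gap are occupied and carry their true positions, and all its non-gap chambers have $s=y_\tau$. The walls are the dilates of those of $y$, and the remaining fields take the values forced by the rule. Property~\eqref{eq_vertex} holds on the boundaries of the gaps because these are upward, and on the sides of the macro-cells because it holds for $y$. So $\Sigma y$ has no error. Its restriction to $N\tau$ depends only on the strings of $\tau$ and of its three neighbours.

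Conversely, let $z$ be any configuration. Call an occupied cell \textsf{aligned} if it carries its true position. Fix, periodically, a side of a non-gap chamber in each macro-cell. Let $(\Delta z)_\tau$ be the outgoing string on the chosen side in $N\tau$ if all cells of that chamber are aligned, and $0$ otherwise. Then $\Delta\Sigma y=y$.

Consider a macro-cell at distance more than $5N$ from the errors of $z$. If one of its cells is aligned, then all its cells outside the gap are, and all its non-gap chambers hold the same string. The cells across its sides are aligned or blank, so the machines check the compatibility of the strings of $\Delta z$. Thus $\Delta z$ has no error there, and $\Sigma\Delta z$ is $z$ with its non-aligned cells erased. Note that an occupied neighbour of a surviving cell also survives.

For $o\in\Z^2$, the configuration $\theta_{-o}\Sigma^j\Delta^j\theta_oz$ depends only on $o$ modulo $N^j$. Its macro-cells of side $N^j$, and their chambers, are said to be of \textsf{level} $j$. By induction on $j$, the following holds at distance more than $10N^j$ from the errors of $z$, distances being measured in the original coordinates.
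\begin{itemize}
\item[$(*)$] The configuration $\Delta^j\theta_oz$ has no error, and $\theta_{-o}\Sigma^j\Delta^j\theta_oz$ is obtained from $z$ by erasing cells. Each occupied cell of $z$ survives for exactly one class $o$ modulo $N^j$.
\end{itemize}
We call this class the \textsf{$j$-offset} of the cell. Its successive digits are read from the position of the cell and from the positions encoded by the macro-cells containing it. So it is determined by $z$ within distance $10N^j$ of the cell.

The next lemma shows that a small hole does not disturb the decoding, and that only one offset occurs.

\begin{lemma}\label{lem_hole}
There is $C$ with the following property. Let $k\geq1$ and $h=N^k/1000$. Suppose that all errors of $z$ in $B_{CN^k}$ lie in $B_{N^{k-1}}$. Then $z$ agrees on $B_{40h}\setminus B_{20h}$ with $\theta_{-o}\Sigma^ky$, for some $o\in[0,N^k)^2$ and $y\in X_0$.

If $z$ has no error in $B_{CN^k}$, then the agreement holds on all of $B_{40h}$, and the restriction of $z$ to $B_{40h}$ is determined by $z$ outside $B_{N^{k-1}}$.
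\end{lemma}

\begin{proof}
We work in $B_{(C-20)N^k}$. Fix $o\in[0,N^k)^2$ and consider $\Delta^{k-1}\theta_oz$. In the original coordinates, its chambers have side $h=nN^{k-1}$, and by~$(*)$ its errors lie in $B_{h/2}$.

Call a non-gap chamber \textsf{far} if it is disjoint from $B_{10h}$. Removing the chambers that meet $B_h$ can cut off only chambers within $B_{10h}$, in a corner of a macro-cell or against its gap. So the far chambers of a macro-cell are connected through non-gap chambers without errors. Hence either none of them contains an aligned cell, or all are aligned and hold the same string. Define $y^o$ as $\Delta$ would, but reading a far chamber in each macro-cell. Every side of a macro-cell separates some pair of far chambers, so $y^o$ has no error.

Let $z^o=\theta_{-o}\Sigma^ky^o$, which has no error either. As in~$(*)$, outside $B_{20h}$ the configuration $z^o$ is obtained from $z$ by erasing cells, and each occupied cell of $z$ survives for exactly one $o$. If $z$ has no error, then $y^o=\Delta^k\theta_oz$, and the same holds inside $B_{20h}$. Since $y^o$ is read outside $B_{N^{k-1}}$, this proves the last assertion of the lemma.

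We claim that at most one $z^o$ has an occupied cell meeting $B_{40h}$. Suppose that $z^o$ and $z^{o'}$ both do. By~\eqref{eq_halfdisc} applied to $y^o$, the occupied level-$k$ macro-cells of $z^o$ cover $B_{290h}\cap\{\ell_i\leq-40h\}$ for some $i$. The same holds for $z^{o'}$ with some index $i'$. Choose $p$ with $\ell_i(p)=\ell_{i'}(p)=-100h$ and $|p|=200h$. Both regions contain $B_{10h}(p)$.

In this ball, a horizontal side of a level-$k$ chamber of $z^o$ meets a vertical side of a level-$k$ chamber of $z^{o'}$, at a lattice vertex. Each of these sides borders a non-gap chamber, and gaps of lower levels do not touch it. So this vertex belongs to an occupied cell of $z^o$ and to an occupied cell of $z^{o'}$. By~\eqref{eq_vertex}, the two configurations have an occupied cell in common. This cell lies outside $B_{20h}$, so $o=o'$.

Consequently, $z$ agrees with a single $z^o$ on the required set. By compactness, a configuration without errors in a large enough ball agrees on $B_5$ with an element of $X_0$. For $C$ large, we may thus replace $y^o$ by an element of $X_0$ without changing $z^o$ on $B_{40h}$.
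\end{proof}

Letting $k\to\infty$, we see that all occupied cells of any $x\in X_0$ have the same $j$-offset. Hence, for every $j$,
\begin{equation}\label{eq_selfsim}
x=\theta_{-o}\Sigma^jy\quad\text{for some $o\in\Z^2$ and $y\in X_0$,}
\end{equation}
and $o$ is unique modulo $N^j$ unless $x$ is entirely blank.

\subsection{Proof of Proposition~\ref{prop_rule}}
Attach to the site $u$ the two cells of the square $u+[0,1]^2$. Let $A$ be the set of compatible pairs of strings for these cells, $0$ being the blank pair. To the rule on cells we add the constraints
\[
\sigma_u=\sigma_{u-e_1},\qquad\sigma_u=\sigma_{u-e_2}+w_u ,
\]
where $w_u$ is the wall bit of the horizontal side of the upward cell of $u$, or $0$ if that cell is blank. Walls are complete lines, so each element of $X_0$ has exactly $q$ colourings. On a connected set of sites without errors, the cells determine the colours up to an additive constant.

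\smallskip
(a) Apply Lemma~\ref{lem_hole} with the least $k$ such that $40h\geq r+2$. The resulting pattern is determined by $o$, by $y$ on $B_5$ and by one colour. This leaves at most $CN^{2k}\leq Cr^2$ possibilities.

\smallskip
(b) In an occupied macro-cell of level $j$, the proportion of occupied cells is $(1-10^{-6})^j$. By~\eqref{eq_selfsim}, the proportion of occupied cells in $B_R$ tends to $0$, uniformly on $X$. On a blank ball, the colour is constant.

\smallskip
(c) Apply Lemma~\ref{lem_hole} with the least $k$ such that $N^{k-1}\geq r+2$. Colour $\theta_{-o}\Sigma^ky$ so that it matches $\omega$ on the annulus, and write it on $B_{30h}$. This removes the errors. The last assertion of the lemma shows that, for any $r'\geq1$, two configurations without errors in $B_{Cr'}$ that agree outside $B_{r'}$ are equal. Both statements in~(c) follow for all large $C_0$.

\smallskip
(e) By~\eqref{eq_selfsim}, the distance between two walls is a multiple of $N^j$ for every $j$, so there is at most one wall. For the same reason, an element of $X_0$ that is not entirely blank has no non-zero period.

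Take a ball of radius $20$ centred at a vertex on a horizontal side of a macro-cell, away from the ports and machines. Fill it with true positions, labels $I=\{1,2,3\}$, a wall along that side, and zero work fields. This patch contains no incompatible pair. Centre it at the origin, apply $\Sigma$ repeatedly to the part without errors, and take a subsequential limit. We obtain an element of $X_0$ whose wall is the horizontal axis. One of its colourings is $x^{\rm D}$.

An occupied macro-cell of level $j+1$ contains at least two occupied upward macro-cells of level $j$. Choose one of two such places at each level, and translate the resulting cell to the origin. By compactness, a continuum of sequences of offsets occurs in $X_0$.

\smallskip
(d) On $X$, a symmetric function of radius $r$ is a function of the cells alone, with the same radius. We put the constants in $V$ and set $\Pi1=1$. It then suffices to treat functions $\psi$ on $X_0$ that vanish at the blank configuration. Define
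\[
\calM\psi(y)=\sum_{u\in[0,N)^2}\psi(\theta_u\Sigma y),\qquad y\in X_0 .
\]
If $\psi$ has radius $r$, then $\calM\psi$ has radius $r/N+10$. So $\calM$ preserves the space $W$ of functions on $X_0$ of radius $20$ that vanish at the blank configuration. Let $D=\dim W<\infty$. The restriction of $\calM$ to $W'=\calM^DW$ is invertible.

Let $j$ be the least integer with $N^j\geq r$. Then $\calM^j\psi\in W$, so we can set
\[
\Pi\psi=(\calM|_{W'})^{-(j+D)}\calM^{j+D}\psi\in W' .
\]
A larger $j$ gives the same result, so $\Pi$ is linear. Moreover $\|\Pi\psi\|_\infty\leq C^{j+D}\|\psi\|_\infty\leq Cr^C\|\psi\|_\infty$.

The function $\psi'=\psi-\Pi\psi$ satisfies $\calM^{j+D}\psi'=0$. Write $x\in X_0$ as in~\eqref{eq_selfsim} at level $j+D$. Then $u\mapsto\psi'(\theta_ux)$ has zero sum on each square of side $N^{j+D}$ of the corresponding grid. On each square, it is therefore the divergence of a unique flow along a fixed spanning tree. Let $F_i(x)$ be the flow from $0$ to $e_i$. The construction commutes with translations, so $\psi'=\sum_i(F_i-F_i\circ\theta_{-e_i})$ on $X_0$.

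If $x$ is blank within distance $4N^{j+D}$ of the origin, then $F_i(x)=0$, whatever the grid. Otherwise, the grid is given by the offset of an occupied cell within that distance. Hence $F_i$ has radius $Cr$, and $\|F_i\|_\infty\leq Cr^2\|\psi'\|_\infty$.

Extend the $F_i$ and the elements of $W$ by zero to the patterns that do not occur in $X$. Let $V$ be spanned by $W$ and the constants, and define $g$ by the identity in~(d). Then $g$ has radius $Cr$, is bounded by $Cr^C\|\psi\|_\infty$, and vanishes on $X$. By~(a), it vanishes whenever there is no error in $B_{C'r}$, for a suitable constant $C'$. It remains to take $C_0$ larger than all the constants above.\qed

\begin{thebibliography}{99}

\bibitem{Aiz} M.~Aizenman, \emph{Translation invariance and instability of phase coexistence in the two-dimensional Ising system}, Comm. Math. Phys. 73 (1980), 83--94.

\bibitem{AP} J.~E. Anderson and I.~F. Putnam, \emph{Topological invariants for substitution tilings and their associated $C^*$-algebras}, Ergodic Theory Dynam. Systems 18 (1998), 509--537.

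\bibitem{BDLT} S.~Balasubramanian, M.~Davydova, T.-C. Lin and R.~Thorngren, \emph{A thermally and perturbatively stable classical spin model in two dimensions}, arXiv:2610.22548.

\bibitem{CDIV} L.~Coquille, H.~Duminil-Copin, D.~Ioffe and Y.~Velenik, \emph{On the Gibbs states of the noncritical Potts model on $\Z^2$}, Probab. Theory Related Fields 158 (2014), 477--512.

\bibitem{CV} L.~Coquille and Y.~Velenik, \emph{A finite-volume version of Aizenman--Higuchi theorem for the 2d Ising model}, Probab. Theory Related Fields 153 (2012), 25--44.

\bibitem{Dob} R.~L. Dobrushin, \emph{Gibbs state describing coexistence of phases for a three-dimensional Ising model}, Theory Probab. Appl. 17 (1973), 582--600.

\bibitem{DS} R.~L. Dobrushin and S.~B. Shlosman, \emph{The problem of translation invariance of Gibbs states at low temperatures}, Soviet Sci. Rev. Sect. C Math. Phys. Rev. 5 (1985), 53--195.

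\bibitem{DRS} B.~Durand, A.~Romashchenko and A.~Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012), 731--764.

\bibitem{vEMZ} A.~C.~D. van Enter, J.~Mi\k{e}kisz and M.~Zahradn\'{\i}k, \emph{Nonperiodic long-range order for fast-decaying interactions at positive temperatures}, J. Stat. Phys. 90 (1998), 1441--1447.

\bibitem{FS} J.~Fr\"ohlich and T.~Spencer, \emph{The phase transition in the one-dimensional Ising model with $1/r^2$ interaction energy}, Comm. Math. Phys. 84 (1982), 87--101.

\bibitem{Gac} P.~G\'acs, \emph{Reliable cellular automata with self-organization}, J. Stat. Phys. 103 (2001), 45--267.

\bibitem{Gal} G.~Gallavotti, \emph{The phase separation line in the two-dimensional Ising model}, Comm. Math. Phys. 27 (1972), 103--136.

\bibitem{Geo} H.-O. Georgii, \emph{Gibbs Measures and Phase Transitions}, de Gruyter, Berlin, 1988.

\bibitem{GH} H.-O. Georgii and Y.~Higuchi, \emph{Percolation and number of phases in the two-dimensional Ising model}, J. Math. Phys. 41 (2000), 1153--1169.

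\bibitem{GM} A.~Glazman and I.~Manolescu, \emph{Structure of Gibbs measures for planar FK-percolation and Potts models}, Probab. Math. Phys. 4 (2023), 209--256.

\bibitem{GKLM} S.~Goldstein, R.~Kuik, J.~L. Lebowitz and C.~Maes, \emph{From PCA's to equilibrium systems and back}, Comm. Math. Phys. 125 (1989), 71--79.

\bibitem{Hig} Y.~Higuchi, \emph{On the absence of non-translation invariant Gibbs states for the two-dimensional Ising model}, in Random Fields (Esztergom, 1979), North-Holland, 1981, 517--534.

\bibitem{LM} J.~L. Lebowitz and A.~E. Mazel, \emph{On the uniqueness of Gibbs states in the Pirogov--Sinai theory}, Comm. Math. Phys. 189 (1997), 311--321.

\bibitem{Mie} J.~Mi\k{e}kisz, \emph{Quasicrystal problem -- on rigidity of non-periodic structures from statistical mechanics point of view}, arXiv:2412.19594.

\bibitem{MT} J.~Mi\k{e}kisz and S.~Taati, \emph{Quasicrystalline Gibbs states in 4-dimensional lattice-gas models with finite-range interactions}, arXiv:2512.24436.

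\bibitem{Sad} L.~Sadun, \emph{Exact regularity and the cohomology of tiling spaces}, Ergodic Theory Dynam. Systems 31 (2011), 1819--1834.

\end{thebibliography}

\end{document}
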